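\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\bE{\mathbb E}
\newcommand\1{\mathds 1}
\newcommand\cK{\mathcal K}
\newcommand\cF{\mathcal F}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cT{\mathcal T}
\newcommand\Fb{\overline{F}}
\newcommand\ii{\infty}
\newcommand\pscal[1]{\left\langle #1\right\rangle}
\newcommand\norm[1]{\left\| #1\right\|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dv}{div}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
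\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[No crystalline order in disordered quantum Coulomb systems]{Absence of crystalline order in disordered quantum Coulomb systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that an arbitrarily weak Gaussian random potential prevents quantum electrons with Coulomb interaction from forming a Wigner crystal, in dimensions two and three, at every density and every temperature including zero. In dimension three the system may also contain point nuclei distributed according to a Poisson process. This establishes, for the electron gas, a prediction made by Larkin in 1970. The density wave induced by a periodic potential of size $h$ is $O(h^{1/3-\epsilon})$ in dimension three and $O(h^{1-\epsilon})$ in dimension two, and the structure factor has no Bragg peak.
\end{abstract}

\section{Introduction}

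The mathematical theory of large Coulomb systems has mostly been concerned with their free energy. After the proof of the stability of matter by Dyson and Lenard~\cite{DL}, the existence of the thermodynamic limit was obtained by Lieb and Lebowitz~\cite{LL} for electrons and nuclei, by Lieb and Narnhofer~\cite{LN} for the electron gas, and by Fefferman~\cite{Fef} for crystals. Hainzl, Lewin and Solovej~\cite{HLS} gave a general method, which Blanc and Lewin~\cite{BL12} extended to randomly distributed nuclei. These theorems do not tell us which phases the electrons can form, nor whether disorder changes these phases.

The most famous ordered phase is the \emph{Wigner crystal}~\cite{Wig}. At low density and low temperature, electrons in a uniform background are expected to break translation invariance and to arrange on a lattice. Proving this is a major open problem, see~\cite{BL15,Lew}. Any real sample contains some disorder, however, and Larkin~\cite{Lar} argued in 1970 that a lattice which is free to slide cannot survive it in dimension $d<4$. Displacing a region of size $\ell$ by one lattice spacing costs an elastic energy $\ell^{d-2}$. In a random potential of strength $\sigma$ it can bring a gain $\sigma\ell^{d/2}$. Positional order should therefore be lost beyond the \emph{Larkin length}
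\begin{equation}
\ell_\sigma=\sigma^{-\frac{2}{4-d}}.
\label{eq:Larkin}
\end{equation}
This argument is the basis of the physical theory of pinned vortex lattices and Wigner crystals~\cite{GL,CGL}. We refer to~\cite{DS} for a recent discussion of the two-dimensional electron gas.

For spin systems the corresponding prediction is due to Imry and Ma~\cite{IM}, and it was proved in a celebrated paper of Aizenman and Wehr~\cite{AW}. Quantum spins were treated by Aizenman, Greenblatt and Lebowitz~\cite{AGL}, and Dario, Harel and Peled~\cite{DHP} obtained power-law bounds for classical spins with a continuous symmetry in dimension $d\leq3$. All these works deal with an internal symmetry of a lattice model. For translations, the theorems of Mermin~\cite{Mer}, Fr\"ohlich and Pfister~\cite{FP} and Richthammer~\cite{Ric} exclude crystals in two dimensions, but they rely on thermal fluctuations and say nothing about ground states or about dimension three. To our knowledge, Larkin's prediction has not been proved for a three-dimensional system of interacting particles, even with short range forces.

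In this paper we prove it for the many-body Schr\"odinger equation with Coulomb interaction. Our precise statements are given in the next section. In short, if we try to select a crystal by adding the potential $h\cos(K\cdot x)$ in a large cube $D$, then the electronic density $\rho_h$ satisfies
\begin{equation}
\limsup_{|D|\to\ii}\frac1{|D|}\left|\bE\int_De^{iK\cdot x}\rho_h(x)\,dx\right|\leq C\,h^{\frac{4-d}{d}-\epsilon}.
\label{eq:intro}
\end{equation}
In dimension three, $1/3$ is the exponent suggested by the variational theory of the Bragg glass~\cite{GL}. We then turn to the system at $h=0$ and show that it contains no large crystallites, even if their orientations and positions are allowed to depend on the disorder and to fluctuate. For the electron gas we obtain a power-law decay of positional order beyond the length~\eqref{eq:Larkin}, up to an arbitrarily small loss in the exponents.

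The idea of the proof is that a weak periodic potential can be hidden in the noise. We deform the whole system (electrons, nuclei, disorder and periodic potential) by a slowly varying shear. This does not change the law of the disorder and, since a shear creates no charge, it only costs an elastic energy, in spite of the long range of the Coulomb potential. On the other hand a random shear turns part of the periodic potential into a small additional noise, to which the averaged free energy responds at second order only. This response is itself controlled by the estimate that we are trying to prove, and an induction leads to the exponent in~\eqref{eq:intro}.

Several ingredients have a history. Displacement waves were used by Mermin~\cite{Mer}, and the cancellation of first order terms between two opposite deformations appears in~\cite{FP,AW}. Bounding a susceptibility by a Gaussian integration by parts is the idea of Schwartz and Soffer~\cite{SS}, and related inequalities between exponents are known in the physics of elastic glasses~\cite{Fel}. Transporting the electric field in order to estimate a deformed Coulomb energy is a technique from the theory of classical Coulomb gases, see~\cite{Ser}. The passage from the response to the order parameter is in the spirit of~\cite{KT}.

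\section{Main results}

\subsection{The random environment}
Let $d\in\{2,3\}$. When $d=2$ we view $\R^2$ as a plane in $\R^3$, and the particles interact through the three-dimensional Coulomb potential. The electrons live in the cube $D=(0,L)^d$, with $L\in\N$. Their environment has three components.

The first is a uniform positive background of density $\rho_0\geq0$ in $D$. The second is a random set $\cK=\{(R,z)\}$ of point nuclei. Their positions $R$ form a Poisson process in $D$ of intensity $\lambda\geq0$, and their charges $z$ are independent and identically distributed in $[0,\bar Z]$. We only allow $\lambda>0$ when $d=3$. The case $\lambda=0$ is the electron gas, whereas $\rho_0=0$ gives the Poisson nuclei considered in~\cite{BL12}.

The third component is the stationary Gaussian potential
$$\sigma V_\xi(x)=\sigma\int_{\R^d}\phi(x-y)\,\xi(dy),\qquad 0<\sigma\leq1.$$
Here $\phi\in C^\ii_c(\R^d)$ is real and $\xi$ is a white noise, independent of $\cK$. The wave vectors to which this potential couples form the open set
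$$\cO:=\big\{K\in\R^d\setminus\{0\}\ :\ \widehat\phi(K)\neq0\big\}.$$
We typically think of a function with $\widehat\phi>0$, for which $\cO=\R^d\setminus\{0\}$.

\subsection{The free energy of the electrons}
To electrons located at $x_1,...,x_N$ we associate the total charge distribution and its Coulomb energy,
$$\nu=\sum_{n=1}^N\delta_{x_n}-\rho_0\1_D\,dx-\sum_{(R,z)\in\cK}z\,\delta_R,\qquad U(\nu)=\frac12\iint_{x\neq y}\frac{d\nu(x)\,d\nu(y)}{|x-y|}.$$
In an external potential $V$ the Hamiltonian is
$$H_N=\sum_{n=1}^N\big(-\Delta_{x_n}+V(x_n)\big)+U(\nu),$$
with form domain $\bigwedge_1^NH^1_0(D)$. Spin would play no role and is omitted. Given $T\geq0$ and $\mu\in\R$, the grand canonical free energy is
\begin{equation}
\boxed{\cF(\cK,V)=\min_\Gamma\cE(\Gamma),\qquad \cE(\Gamma)=\tr\Big(\bigoplus_{N\geq0}(H_N-\mu N)\,\Gamma\Big)+T\tr\Gamma\log\Gamma,}
\label{eq:F}
\end{equation}
where $\Gamma$ runs over the states in Fock space which commute with the particle number. A minimizer is called an \emph{equilibrium state}. It is the Gibbs state for $T>0$. For $T=0$ it need not be unique, and our results hold for every measurable choice. We denote by $\rho$ its density and by $\pscal{\cdot}$ the expectation, in this state, of a function of the positions. The average over the disorder is denoted by $\bE$.

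\subsection{Absence of crystalline order}
In what follows $\Sigma$ is a fixed compact subset of $\cO$, which we may assume to satisfy $\Sigma=-\Sigma$. The constants may depend on $\Sigma$, $\rho_0$, $\lambda$, $\bar Z$, $\phi$, $T$, $\mu$ and on the exponents, but never on $\sigma$, $h$, $\ell$ or $L$.

In a crystal, a periodic potential of size $h$ with the right wave vector lowers the free energy per unit volume by an amount proportional to $h$. Our first theorem excludes this.

\begin{theorem}[No breaking of translation invariance]\label{thm:response}
Let $1\leq p<4/d$. There is a constant $C$ such that, for $0<h\leq\sigma\leq1$,
\begin{equation}
\boxed{\limsup_{L\to\ii}\ \sup_W\ \frac{\big|\bE\,\cF(\cK,\sigma V_\xi+W)-\bE\,\cF(\cK,\sigma V_\xi)\big|}{|D|}\leq C\left(\frac h\sigma\right)^p,}
\label{eq:response}
\end{equation}
where the supremum is over all real functions $W$ on $\R^d$ with $\norm{W}_{\ii}\leq h$ and ${\rm supp}\,\widehat W\subset\Sigma$. In particular, if $K\in\Sigma$, $h\leq\sigma/2$ and $\rho_h$ is the density of an equilibrium state for the potential $\sigma V_\xi+h\cos(K\cdot x)$, then
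\begin{equation}
\limsup_{L\to\ii}\frac1{|D|}\left|\bE\int_De^{iK\cdot x}\rho_h(x)\,dx\right|\leq C\,\sigma^{-p}\,h^{p-1}.
\label{eq:m_h}
\end{equation}
\end{theorem}

Let us comment on the limiting exponent $p=4/d$. The quantity $(h/\sigma)^{4/d}$ is smaller than the trivial bound $h$ exactly when $h<\ell_\sigma^{-2}$, which is the crossover given by Larkin's argument. For $d=2$ we almost reach the exponent $p=2$ of linear response theory. For $d=3$, the variational calculation of~\cite{GL} predicts that positional correlations decay like $1/|x|$. The heuristic scaling relations $m\sim\ell^{-1/2}$ and $hm\sim\ell^{-2}$ then give a density wave of amplitude $m\sim h^{1/3}$, in agreement with~\eqref{eq:m_h}.

Next we consider the system without any periodic potential. For a cube $B$, we introduce the local order parameter
$$O_B(x_1,...,x_N):=\sup_{K\in\Sigma}\ \frac1{|B|}\Big|\sum_{x_n\in B}e^{iK\cdot x_n}\Big|$$
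and its average over the sample,
$$m(\ell):=\limsup_{L\to\ii}\frac1{|D|}\int_{\R^d}\bE\pscal{O_{x+[0,\ell)^d}}\,dx.$$
The modulus and the supremum are taken \emph{before} any average. Thus $m(\ell)$ detects a crystal with a Bragg vector in $\Sigma$ even if it floats or rotates, or if it is broken into grains much larger than $\ell$.

\begin{theorem}[Decay of positional order]\label{thm:order}
For the equilibrium states in the potential $\sigma V_\xi$, with any $0<\sigma\leq1$, we have
$$\lim_{\ell\to\ii}m(\ell)=0.$$
If $\lambda=0$, then for every $\epsilon>0$ there is a constant $C$ such that
\begin{equation}
\boxed{m(\ell)\leq C\,\ell^{\epsilon}\left(\frac{\ell_\sigma}{\ell}\right)^{\frac{d(4-d)}8}\qquad\text{for all }\ell\geq\max(2,\ell_\sigma).}
\label{eq:order}
\end{equation}
\end{theorem}

The exponent in~\eqref{eq:order} is $3/8$ for $d=3$ and $1/2$ for $d=2$. We do not expect it to be optimal.

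\begin{corollary}[No Bragg peak]\label{cor:Bragg}
For the equilibrium states in the potential $\sigma V_\xi$, with any $0<\sigma\leq1$, we have
$$\lim_{L\to\ii}\frac1{|D|^2}\ \bE\Big\langle\sup_{K\in\Sigma}\Big|\sum_{n=1}^Ne^{iK\cdot x_n}\Big|^2\Big\rangle=0.$$
\end{corollary}

We emphasize that no assumption is made on the equilibrium states, such as uniqueness, decay of correlations or screening. The Gaussian potential can be as weak as we like, but our proof does need it, see Remark~\ref{rmk:open}.

\section{Proof of Theorem~\ref{thm:response}}

The proof goes as follows.

\smallskip
\noindent$(i)$ We bound the kinetic and electrostatic energies by the volume (Lemma~\ref{lem:apriori}).

\smallskip
\noindent$(ii)$ We show that a volume preserving deformation at scale $\ell$ costs at most $C\ell^{-2}$ per unit volume (Lemma~\ref{lem:elastic}).

\smallskip
\noindent$(iii)$ We bound the linear response of the averaged free energy by its response to an additional noise (Lemma~\ref{lem:noise}).

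\smallskip
\noindent$(iv)$ We average over shear waves (Lemma~\ref{lem:shear}) and conclude by an induction on the exponent $p$.

\subsection*{Step 1. A priori bounds}
Let $q=1+d/2$ and $q'=1+2/d$, which are conjugate exponents. We divide $D$ into unit cells $c$ and denote by $n_c$ the number of nuclei in $c$. With $w(x)=\1(|x|\leq2)/|x|$ and $Y(x)=\sum_{(R,z)\in\cK}w(x-R)$, we define
$$\Xi(\cK,V):=|D|+\sum_cn_c^2+\sum_{R\neq R'}w(R-R')+\int_D\big(Y^q+|V|^q\big).$$
If $n(x)$ is the number of nuclei within distance $2$ of $x$, then $Y(x)^q\leq n(x)^{q-1}\sum_Rw(x-R)^q$. Since $w\in L^{5/2}(\R^3)$, it follows that $\Xi(\cK,V_\xi)$ is bounded by a sum over the cells of the translates of one integrable random variable. By the ergodic theorem there is a constant $A$ such that
\begin{equation}
\bE\,\Xi(\cK,V_\xi)\leq A|D|,\qquad \lim_{L\to\ii}\bE\left[\frac{\Xi(\cK,V_\xi)}{|D|}-A\right]_+=0.
\label{eq:LLN}
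\end{equation}

Let $\theta\in C^\ii_c(\R^3)$ be a radial probability density supported in the ball of radius $1/2$. We write $|x|^{-1}=v_{\rm lr}(x)+v_{\rm sr}(x)$ with $v_{\rm lr}=\theta*\theta*|\cdot|^{-1}$. By Newton's theorem, $0\leq v_{\rm sr}\leq w$ and $v_{\rm sr}$ is supported in the unit ball. Moreover $|\nabla^jv_{\rm sr}(x)|\leq C|x|^{-1-j}$ for $j\leq2$. We have
\begin{equation}
U(\nu)=J(\nu)-\frac{v_{\rm lr}(0)}2\Big(N+\sum_{\cK}z^2\Big)+\frac12\iint_{x\neq y}v_{\rm sr}(x-y)\,d\nu(x)\,d\nu(y),
\label{eq:split}
\end{equation}
where, by Thomson's principle,
\begin{equation}
J(\nu):=\frac12\iint v_{\rm lr}(x-y)\,d\nu(x)\,d\nu(y)=\min_{\dv E=4\pi\theta*\nu}\ \frac1{8\pi}\int_{\R^3}|E|^2.
\label{eq:Thomson}
\end{equation}
We will build trial fields with the following fact. If $g\in L^2(\R^3)$ has zero integral and is supported in a ball of radius $r$, then
\begin{equation}
g=\dv b,\qquad \norm{b}_2\leq Cr\norm{g}_2,
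\label{eq:div}
\end{equation}
with $b$ supported in the same ball and linear in $g$. Indeed, we can take the gradient of the solution of the Neumann problem in the ball, extended by zero. Finally, we let
$$P(\nu):=\iint\1(|x-y|\leq2)\,d|\nu|(x)\,d|\nu|(y)+\iint_{x\neq y}w(x-y)\,d|\nu|(x)\,d|\nu|(y).$$

\begin{lemma}[A priori bounds]\label{lem:apriori}
We have $|\cF(\cK,V)|\leq C\,\Xi(\cK,V)$. Every equilibrium state, with kinetic energy $\cT$ and density $\rho$, satisfies
\begin{equation}
\cT+\int_D\rho^{q'}+\pscal{N+J(\nu)+P(\nu)}\leq C\,\Xi(\cK,V).
\label{eq:apriori}
\end{equation}
\end{lemma}

\begin{proof}
Let $S=\sum_{n<n'}v_{\rm sr}(x_n-x_{n'})$. In the last term of~\eqref{eq:split}, the only negative contributions are the attractions of the electrons to the nuclei and to the background. For any state of finite energy we thus have
$$\cE(\Gamma)\geq\cT+T\tr\Gamma\log\Gamma+\pscal{J+S}-C\int_D(1+Y+|V|)\rho-C\sum_cn_c.$$
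The formula for the ideal Fermi gas gives $\cT/4+T\tr\Gamma\log\Gamma\geq-T\tr e^{\Delta/(4T)}\geq-C|D|$ when $T>0$. The Lieb-Thirring inequality~\cite{LS} states that $\cT\geq C^{-1}\int\rho^{q'}$. By Young's inequality we obtain
\begin{equation}
\cE(\Gamma)\geq C^{-1}\Big(\cT+\int_D\rho^{q'}\Big)+\pscal{J+S}-C\,\Xi.
\label{eq:lower}
\end{equation}
Let $N_c$ be the number of electrons in the cell $c$. Since $v_{\rm sr}(x)\geq1/(2|x|)$ near the origin, dividing the cells into small cubes shows that $\sum_cN_c^2+\sum_{n\neq n'}w(x_n-x_{n'})\leq C(S+N)$. Therefore
$$\pscal{N+P}\leq C\Big(\pscal{S}+\int_D(1+Y)\rho+\Xi\Big)\leq C\Big(\pscal{S}+\int_D\rho^{q'}+\Xi\Big).$$
It only remains to prove that $\cF\leq C\,\Xi$.

Let $Q_c\leq C(1+n_c)$ be the total positive charge in the cell $c$. We fill the lowest Dirichlet modes of $c$ with $Q_c$ electrons, the last mode being possibly partially filled. The resulting one-body density matrix $0\leq\gamma\leq1$ satisfies $\tr(-\Delta)\gamma\leq C\sum_c(1+Q_c)^2$ and $\rho_\gamma\leq2^dQ_c$ on $c$. The associated quasi-free state~\cite{BLS} has a nonnegative entropy and a nonpositive exchange energy. Hence
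$$\cF\leq\tr(-\Delta+V-\mu)\gamma+U(\nu_\gamma),$$
where $\nu_\gamma$ is $\nu$ with the electrons replaced by $\rho_\gamma$. The first term is at most $C\,\Xi$, and so is the short range part of $U(\nu_\gamma)$. Each cell is neutral. Applying~\eqref{eq:div} to the smeared charge of each cell and adding the fields, whose supports have a bounded overlap, we get $J(\nu_\gamma)\leq C\sum_cQ_c^2\leq C\,\Xi$ from~\eqref{eq:Thomson}.
\end{proof}

In the proof of Theorem~\ref{thm:order} we will have to condition the Poisson process. For this reason we work with a slightly larger class of laws. For an integer $M\leq L$, we call \emph{$M$-boxes} the nonempty intersections of $D$ with the open cubes $M\big(j+(0,1)^d\big)$, $j\in\Z^d$.

\begin{definition}[Admissible laws]
A law for the nuclei $\cK$ in $D$ is \emph{$M$-admissible} if $\bE\,\Xi(\cK,0)\leq2A|D|$ and if it is invariant under the flow of every smooth divergence-free vector field compactly supported in the union of the $M$-boxes.
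\end{definition}

The Poisson process is $L$-admissible. In the rest of this section $\cK$ has an $M$-admissible law and is independent of $\xi$, and we study the averaged free energy
$$\boxed{\Fb(f):=\bE\,\cF\big(\cK,\sigma V_\xi+\sigma\phi*f\big).}$$
It only depends on the restriction of $f$ to a fixed neighborhood $D_+$ of $D$, of bounded width. The function $\cF$ is an infimum of affine functions of $V$, so $\Fb$ is \emph{concave}. The variational principle gives
\begin{equation}
\cF(\cK,V')\leq\cF(\cK,V)+\int_D(V'-V)\rho,
\label{eq:variational}
\end{equation}
where $\rho$ is an equilibrium density for $V$. By~\eqref{eq:apriori} and H\"older's inequality we deduce that, with norms taken on $D_+$,
\begin{equation}
\big|\Fb(f)-\Fb(g)\big|\leq C\norm{f-g}_q\big(|D|+\norm{f}_q^q+\norm{g}_q^q\big)^{1/q'}.
\label{eq:Lip}
\end{equation}

Let $F$ be the average of $\cF(\cK,\sigma V_\xi+\sigma\phi*f)$ over $\cK$ only. As a function of $\xi$, it has finite moments of all orders by Lemma~\ref{lem:apriori}. The Cameron-Martin formula~\cite{Bog} reads $\Fb(f+g)=\bE\big(F\,e^{\xi(g)-\norm{g}_2^2/2}\big)$, where $\xi(g)=\int g\,d\xi$. Thus $\Fb$ is smooth on $L^2(D_+)$, even at $T=0$, and
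\begin{equation}
\Fb''(f)[g,g]=\bE\Big(F\,\big(\xi(g)^2-\norm{g}_2^2\big)\Big)\leq0.
\label{eq:second}
\end{equation}

\subsection*{Step 2. The cost of a shear}
This is the only other step in which the form of the Hamiltonian is used.

\begin{lemma}[Elastic inequality]\label{lem:elastic}
Let $\ell\geq1$ and let $u$ be a smooth divergence-free vector field, compactly supported in the union of the $M$-boxes, such that $|\nabla^ju|\leq C_0\ell^{-j}$ for $j=0,1,2$. Let $\Phi_s$ be its flow. Then, for $\norm{f}_\ii\leq1$ and $|s|$ small,
\begin{equation}
\frac{\Fb(f\circ\Phi_s)+\Fb(f\circ\Phi_{-s})}2\leq\Fb(f)+C\,\frac{s^2}{\ell^2}\,|D|,
\label{eq:elastic}
\end{equation}
where $C$ also depends on $C_0$.
\end{lemma}

\begin{proof}
When $d=2$ we extend $\Phi_s$ to $\R^3$ by leaving the third coordinate unchanged. The Lipschitz constant of $(u\cdot\nabla)u$ is at most $C\ell^{-2}$, hence
\begin{gather}
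\Phi_s(x)-\Phi_s(y)=x-y+s\big(u(x)-u(y)\big)+O\big(s^2\ell^{-2}|x-y|\big),\label{eq:expand1}\\
D\Phi_s=1+s\,Du+O\big(s^2\ell^{-2}\big),\qquad\det D\Phi_s=1.\label{eq:expand2}
\end{gather}
We move the nuclei and the noise with the flow: $\cK_s=\{(\Phi_s(R),z)\}$ and $\xi_s(g)=\xi(g\circ\Phi_s)$. The pair $(\cK_s,\xi_s)$ has the same law as $(\cK,\xi)$, so that
$$\Fb(f\circ\Phi_{-s})=\bE\,\cF(\cK_s,V_s),\qquad V_s:=\sigma V_{\xi_s}+\sigma\phi*(f\circ\Phi_{-s}).$$
Let $\Gamma$ be an equilibrium state for $(\cK,V_0)$. As a trial state for $(\cK_s,V_s)$ we take its image under the second quantization of the unitary operator $\psi\mapsto\psi\circ\Phi_{-s}$. The entropy and the particle number do not change. The uniform background is invariant under $\Phi_s$, so the whole charge $\nu$ is replaced by its image $\nu_s$ under $\Phi_s$. We now estimate each term of the energy, averaged over the two values $\pm s$.

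\smallskip
\noindent\textit{$(i)$ Kinetic energy.} Each gradient is multiplied by $(D\Phi_{\pm s})^{-T}$. By~\eqref{eq:expand2} the linear terms cancel and the average is at most $(1+Cs^2\ell^{-2})\cT$.

\smallskip
\noindent\textit{$(ii)$ Short range interaction.} By~\eqref{eq:expand1} and Taylor's formula,
$$\Big|\frac12\sum_\pm v_{\rm sr}\big(\Phi_{\pm s}(x)-\Phi_{\pm s}(y)\big)-v_{\rm sr}(x-y)\Big|\leq C\,\frac{s^2}{\ell^2}\,w(x-y).$$
The last term of~\eqref{eq:split} therefore increases by at most $Cs^2\ell^{-2}P(\nu)$.

\smallskip
\noindent\textit{$(iii)$ External potential.} We have
$$V_s\big(\Phi_s(x)\big)=\sigma\int\phi\big(\Phi_s(x)-\Phi_s(y)\big)\big(\xi(dy)+f(y)\,dy\big).$$
As in $(ii)$, the function $\frac12\sum_\pm V_{\pm s}\circ\Phi_{\pm s}-V_0$ is given by the same integral with a kernel bounded by $Cs^2\ell^{-2}\1(|x-y|\leq C)$. At each point it is thus a Gaussian variable whose mean and standard deviation are $O(s^2\ell^{-2})$. By H\"older's inequality and~\eqref{eq:apriori}, the expectation of its integral against $\rho$ is at most $Cs^2\ell^{-2}|D|$.

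\smallskip
\noindent\textit{$(iv)$ Long range interaction.} For fixed $y$, the function $x\mapsto\theta(\Phi_s(x)-\Phi_s(y))$ has integral one and is supported in the unit ball centered at $y$. By~\eqref{eq:expand1} and~\eqref{eq:div}, we can write
$$\theta\big(\Phi_s(\cdot)-\Phi_s(y)\big)=\theta(\cdot-y)+\dv\big(s\,b_y+b_{y,s}\big),$$
where $b_y$ and $b_{y,s}$ are supported in this ball, $\norm{b_y}_2\leq C\ell^{-1}$ and $\norm{b_{y,s}}_2\leq Cs^2\ell^{-2}$. Let $E$ be the minimizer in~\eqref{eq:Thomson} for $\nu$. The field
$$E_s=E+4\pi\int\big(s\,b_y+b_{y,s}\big)\,d\nu(y)$$
satisfies $\dv E_s=4\pi(\theta*\nu_s)\circ\Phi_s$. Since $\Phi_s$ preserves the volume, the field $(D\Phi_s\,E_s)\circ\Phi_{-s}$ has divergence $4\pi\theta*\nu_s$, and~\eqref{eq:Thomson} gives
$$J(\nu_s)\leq\frac1{8\pi}\norm{D\Phi_s\,E_s}_2^2.$$
The fields $b_y$ and $b_{y'}$ have disjoint supports for $|y-y'|>2$, so $\norm{\int b_y\,d\nu(y)}_2^2\leq C\ell^{-2}P(\nu)$, and similarly for $b_{y,s}$. Using~\eqref{eq:expand2} we find $D\Phi_s\,E_s=E+sE'+E''_s$, where $E'$ does not depend on $s$ and
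$$\norm{E'}_2\leq C\ell^{-1}\big(J(\nu)+P(\nu)\big)^{1/2},\qquad\norm{E''_s}_2\leq Cs^2\ell^{-2}\big(J(\nu)+P(\nu)\big)^{1/2}.$$
The term linear in $s$ cancels again and we obtain
$$\frac{J(\nu_s)+J(\nu_{-s})}2\leq J(\nu)+C\,\frac{s^2}{\ell^2}\big(J(\nu)+P(\nu)\big).$$

Adding the four estimates, and using~\eqref{eq:apriori} and $\bE\,\Xi(\cK,V_0)\leq C|D|$, we arrive at~\eqref{eq:elastic}.
\end{proof}

\subsection*{Step 3. The response to an additional noise}
The Hessian of a concave function at one point can in general not be bounded by its increments. This becomes possible for $\Fb$, because adding a Gaussian noise amounts to dilating the noise which is already there.

\begin{lemma}[Bound on the linear response]\label{lem:noise}
Let $g_1,...,g_n\in L^2(D)$ be real functions such that $\sum_\alpha(\int g_\alpha g)^2\leq\norm{g}_2^2$ for all real $g\in L^2(D)$. Let $\eta=\sum_\alpha\gamma_\alpha g_\alpha$, where the $\gamma_\alpha$ are independent standard Gaussian variables. Then, for every bounded $f$,
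\begin{equation}
-\sum_{\alpha=1}^n\Fb''(f)[g_\alpha,g_\alpha]\leq3\big(\Fb(f)-\bE\,\Fb(f+\eta)\big).
\label{eq:noise}
\end{equation}
\end{lemma}

\begin{proof}
The covariance of $\eta$ is $\sum_\alpha|g_\alpha\rangle\langle g_\alpha|=\sum_i\lambda_i|e_i\rangle\langle e_i|$, where the $e_i$ are orthonormal and $0<\lambda_i\leq1$. Let $a_i=\sqrt{1+\lambda_i}-1\geq\lambda_i/3$ and
$$j(s):=\bE\,\cF\Big(\cK,\ \sigma V_\xi+\sigma\phi*f+s\,\sigma\sum_ia_i\,\xi(e_i)\,\phi*e_i\Big).$$
The function $j$ is concave and $j(0)=\Fb(f)$. The noise $\xi+\sum_ia_i\xi(e_i)e_i$ has the same law as $\xi+\eta$, hence $j(1)=\bE\,\Fb(f+\eta)$. The effect of $s$ is to multiply the standard Gaussian variable $\xi(e_i)$ by $1+sa_i$. Differentiating the Gaussian density and using~\eqref{eq:second}, we get
$$j'(0)=\sum_ia_i\,\bE\Big(F\big(\xi(e_i)^2-1\big)\Big)=\sum_ia_i\Fb''(f)[e_i,e_i]\leq\frac13\sum_\alpha\Fb''(f)[g_\alpha,g_\alpha].$$
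The result follows from the inequality $j(1)-j(0)\leq j'(0)$.
\end{proof}

\subsection*{Step 4. Averaging over shear waves}
For $a\geq1$ let $\cA_a=\{k\in\R^d:1/a\leq|k|\leq a\}$. We denote by $\cB_a(t)$ the set of real functions $f$ on $\R^d$ such that $\norm{f}_\ii\leq t$ and ${\rm supp}\,\widehat f\subset\cA_a$. By Bernstein's inequality, their first and second derivatives are bounded by $C_at$. We introduce
$$G_a(t):=\limsup_{M\to\ii}\ \sup\ \frac{|\Fb(f)-\Fb(0)|}{|D|},$$
where the supremum is over $f\in\cB_a(t)$, $\sigma\in(0,1]$, $L\geq M$ and all the $M$-admissible laws. We say that an exponent $p$ is \emph{good} if, for every $a$, there is a constant $C$ such that $G_a(t)\leq Ct^p$ for $0<t\leq1$. By~\eqref{eq:Lip}, the exponent $p=1$ is good.

In Steps 4 and 5 the constants may depend on $a$, and $o(1)$ denotes a quantity which tends to zero when $M\to\ii$ at fixed $t$ and $\ell$, uniformly in $f$, $\sigma$, $L$ and in the admissible law.

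\begin{lemma}[Averaging over shear waves]\label{lem:shear}
Let $p\geq1$ be good, $a\geq1$ and $0<\delta<1$. For $\ell$ large enough, $0<t\leq\ell^{-d/2}$ and $f\in\cB_a(t)$, we have
\begin{equation}
\frac{\Fb'(f)[\Delta f]}{|D|}\leq C\ell^{-2}+C\,t^2\,\ell^{d}\,\big(\ell^{-d/2+\delta}\big)^p+o(1).
\label{eq:shear}
\end{equation}
\end{lemma}

\begin{proof}
\textit{$(i)$ The vector fields.} Let $\chi$ be a smooth function, compactly supported in the union of the $M$-boxes, which equals one at the points of this union at a distance larger than $\ell$ from its boundary, and such that $|\nabla^j\chi|\leq C\ell^{-j}$ for $j\leq3$. We call \emph{bulk} the set of these points. Its complement in $D_+$ has a volume $o(1)|D|$.

Consider all the indices $\alpha=(k,i,j,\vartheta)$, where $k\in(2\pi/L)\Z^d$ with $1\leq\ell|k|\leq2$, $1\leq i<j\leq d$ and $\vartheta\in\{0,\pi/2\}$. For $M$ large their number $n$ is of order $(L/\ell)^d$. Denoting by $(\mathbf e_i)$ the canonical basis, we define
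$$u_\alpha=\frac1{|k|}\big(\mathbf e_i\partial_j-\mathbf e_j\partial_i\big)\big(\chi\,\sin(k\cdot x+\vartheta)\big).$$
These fields satisfy the assumptions of Lemma~\ref{lem:elastic}. In the bulk they coincide with the shear waves $u^0_\alpha=|k|^{-1}(k_j\mathbf e_i-k_i\mathbf e_j)\cos(k\cdot x+\vartheta)$, for which
\begin{equation}
(u^0_\alpha\cdot\nabla)u^0_\alpha=0,\qquad\frac1n\sum_\alpha u^0_\alpha\otimes u^0_\alpha=\frac{\rm Id}{d^2}.
\label{eq:isotropy}
\end{equation}
The second identity follows from $\sum_{i<j}(k_j\mathbf e_i-k_i\mathbf e_j)^{\otimes2}=|k|^2\,{\rm Id}-k\otimes k$ and the cubic symmetry of the set of the $k$'s.

Dividing~\eqref{eq:elastic} by $s^2$ and letting $s\to0$, we find
$$\Fb'(f)\big[(u_\alpha\cdot\nabla)^2f\big]+\Fb''(f)[u_\alpha\cdot\nabla f,u_\alpha\cdot\nabla f]\leq C\ell^{-2}|D|.$$
By~\eqref{eq:isotropy}, the average over $\alpha$ of $(u_\alpha\cdot\nabla)^2f$ equals $\Delta f/d^2$ in the bulk, and it is bounded elsewhere. Using~\eqref{eq:Lip} outside of the bulk, we obtain
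\begin{equation}
\frac{\Fb'(f)[\Delta f]}{d^2}\leq\big(C\ell^{-2}+o(1)\big)|D|-\frac1n\sum_\alpha\Fb''(f)[u_\alpha\cdot\nabla f,u_\alpha\cdot\nabla f].
\label{eq:Bogoliubov}
\end{equation}

\smallskip
\noindent\textit{$(ii)$ The additional noise.} For $g\in L^2(D)$, the integral $\int g\,u_\alpha\cdot\nabla f$ is a linear combination, with bounded coefficients, of the Fourier integrals at $\pm k$ of the functions $g\chi\,\partial_if$ and $g\,\ell\,\partial_j\chi\,\partial_if$. By Parseval's identity in $D$,
$$\frac1n\sum_\alpha\Big(\int g\,u_\alpha\cdot\nabla f\Big)^2\leq\frac{CL^d\,t^2}n\norm{g}_2^2\leq\Lambda\norm{g}_2^2,\qquad\Lambda:=C_1t^2\ell^d,$$
for a suitable constant $C_1$. Lemma~\ref{lem:noise} applies to $g_\alpha=(n\Lambda)^{-1/2}u_\alpha\cdot\nabla f$, and~\eqref{eq:Bogoliubov} becomes
\begin{equation}
\frac{\Fb'(f)[\Delta f]}{d^2}\leq\big(C\ell^{-2}+o(1)\big)|D|+3\Lambda\big(\Fb(f)-\bE\,\Fb(f+\eta)\big).
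\label{eq:key}
\end{equation}
At every point, the Gaussian field $\eta$ has a variance at most $Ct^2/\Lambda\leq C\ell^{-d}$.

\smallskip
\noindent\textit{$(iii)$ Truncation.} Let $\eta^0$ be defined like $\eta$, with $u^0_\alpha$ in place of $u_\alpha$. It satisfies the same bound on the variance, it equals $\eta$ in the bulk, and its Fourier transform is supported in $\cA_{2a}$ when $\ell\geq4a$. Let $\kappa$ be a real Schwartz function such that $\widehat\kappa$ is supported in $\cA_{3a}$ and convolution by $\kappa$ is the identity on functions with spectrum in $\cA_{2a}$. With $\tau=\ell^{-d/2+\delta}$ we put
$$\eta^1=\kappa*\big(\eta^0\,\1(|\eta^0|\leq\tau)\big),\qquad\text{so that}\qquad\eta^0-\eta^1=\kappa*\big(\eta^0\,\1(|\eta^0|>\tau)\big).$$
The Gaussian tail bound gives $\bE\int_{D_+}|\eta-\eta^1|^q\leq\big(C\exp(-\ell^{2\delta}/C)+o(1)\big)|D|$. By~\eqref{eq:Lip} and H\"older's inequality,
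$$\bE\,\big|\Fb(f+\eta)-\Fb(f+\eta^1)\big|\leq\big(C\exp(-\ell^{2\delta}/C)+o(1)\big)|D|.$$
On the other hand $f$ and $f+\eta^1$ both belong to $\cB_{3a}(C\tau)$, and $C\tau\leq1$ for $\ell$ large. Since $p$ is good, we have $\Fb(f)-\Fb(f+\eta^1)\leq(C\tau^p+o(1))|D|$. Inserting the last two estimates in~\eqref{eq:key} proves~\eqref{eq:shear}.
\end{proof}

\subsection*{Step 5. Induction on the exponent}
We now integrate~\eqref{eq:shear} along the heat flow, which erases the functions of $\cB_a(t)$.

\begin{proposition}[Good exponents]\label{prop:good}
Every exponent $1\leq p<4/d$ is good.
\end{proposition}

\begin{proof}
Assume that $p\in[1,4/d)$ is good and let
$$\psi(p):=\frac{4}{2+d-dp/2}.$$
We have $\psi(p)<4/d\leq2$. We also have $\psi(p)>p$, because this is equivalent to $(4-dp)(2-p)>0$. We claim that every exponent in $[1,\psi(p))$ is good.

By~\eqref{eq:Lip} it suffices to consider small values of $t$. We take $\ell=t^{-\psi(p)/2}$, which satisfies $t\leq\ell^{-d/2}$ and $\ell^{-2}=t^2\ell^{d-dp/2}=t^{\psi(p)}$. If $f\in\cB_a(t)$, then $f_r=e^{r\Delta}f$ belongs to $\cB_a(t)$ for all $r\geq0$. Lemma~\ref{lem:shear} therefore gives
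$$\frac{d}{dr}\Fb(f_r)=\Fb'(f_r)[\Delta f_r]\leq\big(Ct^{\psi(p)}\ell^{\delta p}+o(1)\big)|D|.$$
With $\kappa$ as above, $\norm{f_r}_\ii\leq t\,\|e^{r\Delta}\kappa\|_1\leq Cte^{-r/C}$. For $r=C\log(1/t)$ this is at most $t^2$, and then $|\Fb(f_r)-\Fb(0)|\leq Ct^2|D|$ by~\eqref{eq:Lip}. Integrating up to this value of $r$, we get
$$\Fb(0)-\Fb(f)\leq\big(Ct^{\psi(p)}\ell^{\delta p}\log(1/t)+o(1)\big)|D|.$$
The same bound holds for $\Fb(f)-\Fb(0)$, which by concavity is at most $\Fb(0)-\Fb(-f)$. Since $\delta$ is arbitrarily small, the claim follows.

Let $p_*\geq1$ be the supremum of the good exponents. If $p_*<4/d$, the claim and the continuity of $\psi$ imply $p_*\geq\psi(p_*)>p_*$, which is absurd.
\end{proof}

We can now conclude. Let $W$ be as in Theorem~\ref{thm:response}. Since $\Sigma$ is a compact subset of $\cO$, the function $1/\widehat\phi$ coincides near $\Sigma$ with a smooth compactly supported function. Hence
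\begin{equation}
W=\sigma\phi*f\qquad\text{with}\quad f\in\cB_a(Ch/\sigma),
\label{eq:W_f}
\end{equation}
for some $a$ depending only on $\Sigma$. The estimate~\eqref{eq:response} follows from Proposition~\ref{prop:good} with $M=L$ (or directly from~\eqref{eq:Lip} if $Ch/\sigma>1$). To get~\eqref{eq:m_h}, we apply~\eqref{eq:variational} with $V'-V=\pm h\cos(K\cdot x)$ and $\pm h\sin(K\cdot x)$, take the expectation and use~\eqref{eq:response}. This ends the proof of Theorem~\ref{thm:response}.\qed

\section{Proof of Theorem~\ref{thm:order}}

If the equilibrium state had local crystalline order, its free energy could be lowered by a weak potential which fits the crystal in each cube of size $\ell$. This potential depends on the disorder, so Theorem~\ref{thm:response} does not apply to it directly. We will use that it can be chosen in a small family. In this section $1<p<4/d$, $2\leq\ell\leq L$, and $o(1)$ refers to the limit $L\to\ii$.

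\subsection*{Step 1. Selecting a crystal}
We tile $\R^d$ with cubes $B$ of side $\ell$, with centers $c_B$, and keep those which meet $D$. Our estimates are uniform in the position of the tiling, over which we will average. Let $\kappa$ now be a real Schwartz function of integral one, with $\widehat\kappa$ supported in a ball so small that $\Sigma':=\Sigma+{\rm supp}\,\widehat\kappa\subset\cO$. We let $\chi_B=\kappa*\1_B$.

We fix an $\ell^{-2}$-dense subset of $\Sigma\times[0,2\pi]$ with at most $C\ell^{2d+2}$ elements. A \emph{pattern} $\beta$ is the choice of one element $(K_B,\vartheta_B)$ of this set for each $B$. The number $\mathsf N$ of patterns satisfies
\begin{equation}
\log\mathsf N\leq C|D|\,\ell^{-d}\log\ell.
\label{eq:patterns}
\end{equation}
To each pattern we associate the potential
$$W_\beta(x)=\sum_B\chi_B(x)\cos\big(K_B\cdot(x-c_B)+\vartheta_B\big).$$
Its Fourier transform is supported in $\Sigma'$, and $|W_\beta|+|\nabla W_\beta|\leq C_2$ for some constant $C_2\geq1$. Writing $\mathbb W_\beta=\sum_nW_\beta(x_n)$, we have in every configuration
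\begin{equation}
\sum_B|B|\,O_B\leq-\min_\beta\mathbb W_\beta+\sum_ne(x_n),\qquad e:=\frac C\ell+\sum_B|\chi_B-\1_B|.
\label{eq:O_W}
\end{equation}
Since $\norm{\chi_B-\1_B}_1\leq C\ell^{d-1}$, the average of $e(x)$ over the position of the tiling is at most $C/\ell$.

Let $0<h\leq\sigma/C_2$. We define a partition of unity in configuration space by
$$\zeta_\beta^2=\frac{e^{-h\mathbb W_\beta}}{\sum_{\beta'}e^{-h\mathbb W_{\beta'}}}.$$
The Gibbs variational principle and a direct differentiation give
$$\sum_\beta\zeta_\beta^2\,h\mathbb W_\beta\leq h\min_\beta\mathbb W_\beta+\log\mathsf N,\qquad\sum_\beta|\nabla\zeta_\beta|^2\leq\frac{h^2}4\max_\beta|\nabla\mathbb W_\beta|^2\leq Ch^2N.$$
Let $\Gamma$ be the equilibrium state for $\sigma V_\xi$ and write $\zeta_\beta\Gamma\zeta_\beta=\pi_\beta\Gamma_\beta$, where $\Gamma_\beta$ is a state and $\sum_\beta\pi_\beta=1$. By the IMS formula, the mean energy of the $\Gamma_\beta$ exceeds that of $\Gamma$ by at most $Ch^2\pscal N$. When $T>0$, their mean entropy is at least that of $\Gamma$ minus $\log\mathsf N$. Indeed, the block matrix $(\zeta_\beta\Gamma\zeta_{\beta'})_{\beta,\beta'}$ has the same entropy as $\Gamma$, and removing its off-diagonal blocks can only increase the entropy.

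We use $\Gamma_\beta$ as a trial state for $\cF_\beta:=\cF(\cK,\sigma V_\xi+hW_\beta)$. With $\cF_0:=\cF(\cK,\sigma V_\xi)$ we obtain
$$\min_\beta\cF_\beta\leq\sum_\beta\pi_\beta\cF_\beta\leq\cF_0+h\big\langle\min_\beta\mathbb W_\beta\big\rangle+(1+T)\log\mathsf N+Ch^2\pscal N.$$
We combine this with~\eqref{eq:patterns} and~\eqref{eq:O_W}, average over the position of the tiling, and use that $\bE\pscal N\leq C|D|$. This gives
\begin{equation}
h\,m(\ell)\leq\limsup_{L\to\ii}\ \sup_{\rm tilings}\frac{\bE\big(\cF_0-\min_\beta\cF_\beta\big)}{|D|}+C\Big(\frac{\log\ell}{\ell^d}+h^2+\frac h\ell\Big).
\label{eq:selection}
\end{equation}

\subsection*{Step 2. Dependence of the pattern on the noise}
Let $F_\beta(\cK)$ and $F_0(\cK)$ be the averages of $\cF_\beta$ and $\cF_0$ over $\xi$ only. We claim that
\begin{equation}
\bE\big(\cF_0-\min_\beta\cF_\beta\big)\leq\bE\big(F_0(\cK)-\min_\beta F_\beta(\cK)\big)+\big(C\sigma\ell^{-d/2}\log\ell+o(1)\big)|D|.
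\label{eq:concentration}
\end{equation}
Consider the event $\Xi(\cK,V_\xi)\leq2A|D|$. By~\eqref{eq:LLN} and Lemma~\ref{lem:apriori}, its complement contributes $o(1)|D|$ to both expectations. On this event, let $\rho$ be an equilibrium density for one of the potentials $\sigma V_\xi+hW_\beta$, or for the potential $0$. With $\check\phi(x)=\phi(-x)$, Lemma~\ref{lem:apriori} gives
\begin{equation}
\norm{\check\phi*\rho}_2^2\leq C\sum_c\pscal{N_c^2}\leq C\pscal{P(\nu)}\leq C_3|D|.
\label{eq:constraint}
\end{equation}
For fixed $\cK$ with $\Xi(\cK,0)\leq2A|D|$, let $\widetilde\cF_\beta$ be defined like $\cF_\beta$, but with the minimum restricted to the states satisfying $\norm{\check\phi*\rho}_2^2\leq C_3|D|$. This is a nonempty set which does not depend on $\xi$. We have $\widetilde\cF_\beta\geq\cF_\beta$, with equality on our event.

Since $\int\sigma V_\xi\,\rho=\sigma\xi(\check\phi*\rho)$, the variable $\widetilde\cF_\beta$ is an infimum of Gaussian variables of variance at most $v=C_3\sigma^2|D|$. The Gaussian concentration inequality~\cite{Bog} states that $\bE_\xi\exp\big(r(\bE_\xi\widetilde\cF_\beta-\widetilde\cF_\beta)\big)\leq e^{r^2v/2}$ for all $r$. Summing over $\beta$ and optimizing over $r$, we get
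$$\bE_\xi\max_\beta\big[\bE_\xi\widetilde\cF_\beta-\widetilde\cF_\beta\big]_+\leq\sqrt{2v\log(1+\mathsf N)}\leq C\sigma|D|\,\ell^{-d/2}\log\ell.$$
As $\bE_\xi\widetilde\cF_\beta\geq F_\beta(\cK)$, this proves~\eqref{eq:concentration}.

When $\lambda=0$ the $F_\beta$ are deterministic and Theorem~\ref{thm:response}, applied to $\Sigma'$, gives
$$m(\ell)\leq\frac Ch\Big(\Big(\frac h\sigma\Big)^p+\big(\sigma\ell^{-d/2}+\ell^{-d}\big)\log\ell\Big)+Ch+\frac C\ell.$$
For $\ell\geq\ell_\sigma$ we have $\sigma\geq\ell^{-(4-d)/2}\geq\ell^{-d/2}$. Choosing $h=C_2^{-1}\sigma(\sigma\ell^{-d/2})^{1/p}$, we find
$$m(\ell)\leq C\,\sigma^{-1/p}\,\ell^{-\frac d2(1-\frac1p)}\log\ell.$$
Since $\sigma^{-d/4}=\ell_\sigma^{d(4-d)/8}$ and $\sigma^{-1}\leq\ell$, the bound~\eqref{eq:order} follows by taking $p$ close to $4/d$.

\subsection*{Step 3. Dependence of the pattern on the nuclei}
We now assume $\lambda>0$, and we fix $\sigma$, $h$ and a large integer $M$. Let $\mathfrak m$ be the collection, for all the $M$-boxes, of the unordered lists of the nuclear charges that they contain. Given $\mathfrak m$, the nuclei are independent and uniformly distributed in their boxes. By~\eqref{eq:LLN} and Jensen's inequality, this conditional law is $M$-admissible, except on a set of values of $\mathfrak m$ whose probability tends to zero when $L\to\ii$.

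Let $\beta=\beta(\cK)$ be a minimizer of $F_\beta(\cK)$. We use Marton's inequality~\cite{Mar}: a product $\mathsf P$ of $n$ probability measures and any other law $\mathsf Q$ can be coupled in such a way that the mean number of differing coordinates is at most $\sqrt{n\,{\rm Ent}(\mathsf Q|\mathsf P)/2}$. We apply it with one coordinate for each $M$-box, $\mathsf P$ being the law of $\cK$ given $\mathfrak m$ and $\mathsf Q$ its law given $(\mathfrak m,\beta)$. The mean relative entropy is at most $\log\mathsf N$. We thus obtain a second Poisson configuration $\cK'$ with the same $\mathfrak m$, which is \emph{independent of $\beta$ given $\mathfrak m$}, and such that the set $\cD$ of the boxes in which $\cK$ and $\cK'$ differ satisfies
\begin{equation}
\bE\,\#\cD\leq C_M|D|\,\ell^{-d/2}\log\ell.
\label{eq:Marton}
\end{equation}
By the conditional independence,~\eqref{eq:W_f} and Proposition~\ref{prop:good}, we have
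\begin{equation}
\bE\big(F_0(\cK)-F_\beta(\cK')\big)\leq\big(C(h/\sigma)^p+\epsilon_M+o(1)\big)|D|,
\label{eq:conditional}
\end{equation}
where $\epsilon_M$ does not depend on $\ell$ and tends to zero when $M\to\ii$. The values of $\mathfrak m$ which are not admissible contribute $o(1)|D|$, again by~\eqref{eq:LLN}.

It remains to compare $F_\beta(\cK')$ with $F_\beta(\cK)$. For an $M$-box $Q$ containing $n_Q$ nuclei, let $Q^+$ be the set of the points of $D$ at distance at most $2$ from $Q$, and
$$X_Q(\cK)=n_Q^2+\int_{Q^+}Y^q+\sum_{R\in Q}\sum_{R'\neq R}w(R-R'),\qquad X=\sum_{Q\in\cD}\big(X_Q(\cK)+X_Q(\cK')\big).$$
We use an equilibrium state for $\cK$ as a trial state for $\cK'$, in the same potential $\sigma V_\xi+hW_\beta$. In each box the two configurations have the same charges, so their difference is neutral. By~\eqref{eq:Thomson} and~\eqref{eq:div}, the energy $J$ increases by at most $C_M(J^{1/2}X^{1/2}+X)$. The second term of~\eqref{eq:split} does not change. In the third one, the loss of attraction between the electrons and the displaced nuclei is at most $C\norm\rho_{q'}X^{1/q}$, and the new repulsion terms are at most $CX$. By~\eqref{eq:apriori} and H\"older's inequality,
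$$\frac{\bE\big(F_\beta(\cK')-F_\beta(\cK)\big)}{|D|}\leq C_M\big(x^{1/2}+x^{1/q}+x\big),\qquad x:=\frac{\bE X}{|D|}.$$
For fixed $M$, the variables $X_Q(\cK)$ and $X_Q(\cK')$ are uniformly integrable, since each is stochastically dominated by one integrable functional of the Poisson process in $\R^3$. Hence~\eqref{eq:Marton} implies that $x\to0$ when $\ell\to\ii$, uniformly in $L\geq\max(\ell,M)$. Inserting this and~\eqref{eq:conditional} in~\eqref{eq:concentration} and~\eqref{eq:selection}, we arrive at
$$\limsup_{\ell\to\ii}m(\ell)\leq C\sigma^{-p}h^{p-1}+\frac{\epsilon_M}h+Ch.$$
We let first $M\to\ii$ and then $h\to0$. This ends the proof of Theorem~\ref{thm:order}.\qed

\section{Proof of Corollary~\ref{cor:Bragg}}

Let $O=\sup_{K\in\Sigma}|\sum_ne^{iK\cdot x_n}|$. For every $\ell$ we have $O\leq\int_{\R^d}O_{x+[0,\ell)^d}\,dx$, so that $\bE\pscal O=o(|D|)$ by Theorem~\ref{thm:order}.

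To pass to the square we use that the system is almost neutral. Let $Z=\rho_0|D|+\sum_\cK z$. The charge $\theta*\nu$ has integral $N-Z$ and is supported in a ball of radius $CL$. Gauss' theorem and the Cauchy-Schwarz inequality on the spheres surrounding this ball give $(N-Z)^2\leq CL\,J(\nu)$. By Lemma~\ref{lem:apriori}, we get $\bE\pscal{(N-Z)^2}\leq CL|D|=o(|D|^2)$. The variance of $Z$ is $O(|D|)$, hence $\bE\pscal{(N-\bE Z)^2}=o(|D|^2)$. Since $O\leq N$, we have
$$O^2\leq O\;\bE Z+N\,|N-\bE Z|,$$
and the average of the right side is $o(|D|^2)$.\qed

\bigskip

We close with two remarks.

\begin{remark}[Magnetic field]
For $d=2$ all our results remain valid in a constant perpendicular magnetic field, on which the constants then depend. The lower bound in Lemma~\ref{lem:apriori} only uses the Lieb-Thirring inequality and a bound on the heat kernel, which both hold with a magnetic field~\cite{LS}. For the upper bound we use in each cell a gauge in which the vector potential is bounded. In Lemma~\ref{lem:elastic}, the flow preserves the area, hence the magnetic field. The one-form $\mathbf A$ of the vector potential and its image under $\Phi_s$ therefore differ by an exact form, which is removed by a gauge transformation. The covariant gradient is then multiplied by $(D\Phi_s)^{-T}$ as before. Nothing else changes.
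\end{remark}

\begin{remark}[What is not proved]\label{rmk:open}
We do not reach the limiting exponent $p=4/d$, and we do not address orientational order, which is expected to survive weak disorder in dimension three. We also cannot take $\sigma=0$ when $\lambda>0$. Lemma~\ref{lem:elastic} still holds in this case, but Lemma~\ref{lem:noise} has no obvious substitute, because a weak smooth potential cannot be hidden in a noise made only of point charges.
\end{remark}

\end{document}
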